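\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\st}{st}

\title{The Finiteness Principle for Lipschitz Selections\\ Holds with a Polynomial Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
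The Steiner point picks a point from every convex body in $\R^d$, and this choice is Lipschitz for the Hausdorff metric. When the bodies are indexed by an arbitrary metric space, a Lipschitz choice may not exist. The finiteness principle of Fefferman and Shvartsman says when it does: if every $2^d$ of the bodies admit a $1$-Lipschitz selection, then the whole family admits a $\gamma(d)$-Lipschitz selection. The number $2^d$ is optimal, but the bound on $\gamma(d)$ that comes from their proof is at least exponential. We prove that $\gamma(d)=O(d^6)$. Polynomial growth is unavoidable, since a loss of $\sqrt d$ remains even if $2^d$ is replaced by any larger number. Polynomial bounds also hold for every norm on $\R^d$, and for low-dimensional sets in a Hilbert space of any dimension. As a consequence, the finiteness principle for interpolation by $C^{1,1}$ functions holds with a polynomial constant too.
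\end{abstract}

\section{Introduction}

In the \emph{Lipschitz selection} problem we are given a metric space $(M,\rho)$ and a nonempty compact convex set $F(x)\subseteq\R^d$ for each $x\in M$. A \emph{selection} of $F$ is a map $f:M\to\R^d$ with $f(x)\in F(x)$ for all $x$. The goal is to find a selection with
\[
\|f(x)-f(y)\|\le L\cdot\rho(x,y)\qquad\forall x,y\in M,
\]
where $L$ is as small as possible.

This problem is the offline relative of convex body chasing~\cite{FL93}. If $M\subseteq\R$ is a set of times, it asks for the least speed at which a player can be inside each request $F(t)$ at time $t$. If $M$ is the family of all convex bodies with the Hausdorff metric and $F(K)=K$, it asks for a Lipschitz \emph{selector}. The best selector is the Steiner point~\cite{PY89}, which also underlies the optimal online chasing algorithms~\cite{AGGT21,Sel20}.

Argue, Gupta and Molinaro~\cite{AGM21} showed that a Lipschitz selector need not be competitive for chasing nested bodies. Their proof has to extend a partial selector that is Lipschitz for an $L_p$ version $D_p$ of the Hausdorff metric. They point out that such extensions can fail to exist, and they build theirs by hand. This is again a Lipschitz selection problem: take $F(K)$ to be the prescribed point if there is one, and $F(K)=K$ otherwise.

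The general existence criterion is a Helly-type theorem. It was conjectured by Brudnyi and Shvartsman~\cite{BS94} and proved by Fefferman and Shvartsman~\cite{FS18}: there is a constant $\gamma(d)$ such that, if $F$ has a $1$-Lipschitz selection on every set of at most $2^d$ points of $M$, then it has a $\gamma(d)$-Lipschitz selection on $M$. With fewer than $2^d$ points no constant works~\cite{Shv02}. However, the proof multiplies the constant at each of $d$ levels of an induction, and loses further factors to bring the number of points down to $2^d$. By contrast, both the Lipschitz constant of the Steiner point and the competitive ratio of chasing are polynomial in $d$. Is an exponential loss inherent in passing from local to global selections? We show that it is not.

\begin{theorem}\label{thm:intro}
Let $(M,\rho)$ be a metric space, and let $F(x)\subseteq\R^d$ be nonempty, compact and convex for each $x\in M$. If $F$ has a $1$-Lipschitz selection on every subset of $M$ with at most $2^d$ points, then $F$ has an $O(d^6)$-Lipschitz selection on $M$.
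\end{theorem}

The norm here is Euclidean. By John's theorem, the result holds for every norm on $\R^d$ with constant $O(d^{6.5})$. In fact the loss depends only on the dimension of the sets $F(x)$, and not on that of the ambient Euclidean space (Theorem~\ref{thm:main}). In the setting of~\cite{AGM21}, Theorem~\ref{thm:intro} says that the best Lipschitz constant of an extension of a partial selector, for $D_p$ or any other metric, is determined up to a factor $O(d^6)$ by families of $2^d$ bodies.

We do not determine the optimal exponent, but some power of $d$ must be lost, already for chasing under a speed limit.

\begin{proposition}\label{prop:lower}
For all integers $d,N\ge1$ and all $\eps>0$, there is an instance in $\R^d$, with $M$ a finite subset of $\R$, in which every $N$ points admit a $(1+\eps)$-Lipschitz selection while every selection on $M$ has Lipschitz constant at least $\sqrt d$.
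\end{proposition}

A classical reduction of Brudnyi and Shvartsman~\cite{BS01} turns Theorem~\ref{thm:intro} into a statement about Whitney's extension problem.

\begin{cor}\label{cor:whitney}
Let $E\subseteq\R^d$ be finite and let $\varphi:E\to\R$. Suppose that on every set of at most $2^{d+1}$ points of $E$, $\varphi$ agrees with a function on $\R^d$ whose gradient is $1$-Lipschitz. Then $\varphi$ extends to a function on $\R^d$ whose gradient is $O(d^6)$-Lipschitz.
\end{cor}

These two statements are proved in Appendix~\ref{app}. We prove Theorem~\ref{thm:intro} in three steps, without using the theorem of~\cite{FS18}.
\begin{enumerate}
\item \emph{From $2^d$ points to $d^{O(d)}$ points} (Section~\ref{sec:small}). On an ultrametric we sweep through the points and apply Helly's theorem once at each of them. The sweep is arranged so that the total loss does not depend on the number of points. Averaging over random ultrametrics then handles every $n$-point space, with a loss that is only logarithmic in $n$.

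\item \emph{From $d^{O(d)}$ points to trees} (Section~\ref{sec:trees}). We cut the tree into pieces, lower the dimension of the sets on each piece by slicing them with a hyperplane, and patch the recursive solutions together. We also confine each recursive solution to a ball whose radius does not depend on its Lipschitz constant. As a result, the losses at the $d$ levels add up instead of multiplying.

\item \emph{From trees to all metric spaces} (Section~\ref{sec:final}). As in~\cite{FS18}, selections on trees let us shrink the sets $F(x)$ until they are Lipschitz for the Hausdorff metric. We then take their Steiner points.
\end{enumerate}
The three steps lose factors of $O(d^3)$, $O(d^{5/2})$ and $O(d^{1/2})$ respectively.

\subsection{Related work}

Convex body chasing goes back to Friedman and Linial~\cite{FL93}. The Steiner point entered the subject through the nested case~\cite{BKLLS20}, and led to $O(d)$-competitive algorithms in general~\cite{AGGT21,Sel20}. Christianson~\cite{Chr26} recently proved a matching lower bound in every norm. Sellke~\cite{Sel20} discusses chasing as an online form of Lipschitz selection. Our results concern the offline problem.

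Before~\cite{FS18}, the finiteness principle was known in special cases, including affine subspaces~\cite{BS01} and convex sets in the plane~\cite{Shv02}. Explicit constants are known for planar sets and for segments~\cite{Shv22}. We know of no earlier subexponential bound on $\gamma(d)$, even with a larger number of points in place of $2^d$. The theorem of~\cite{FS18} also covers $m$-dimensional sets in an arbitrary Banach space, using the Steiner-type selector of~\cite{Shv04}. We leave open whether the constant is polynomial in $m$ in that generality. For interpolation by smooth functions, finiteness principles are due to Brudnyi and Shvartsman~\cite{BS01} and to Fefferman~\cite{Fef05}. Carruth, Frei-Pearson and Israel~\cite{CFI22} obtained constants of the form $\exp(\mathrm{poly}(d))$ for each fixed order of smoothness.

We take a good deal from this literature. The overall plan of passing through trees is that of~\cite{FS18}, and Lemmas~\ref{lem:chain} and~\ref{lem:core} are theirs; we include the short proofs. Induction on the number of long directions, with a Whitney-type decomposition at each level, comes from~\cite{Fef05,FIL16,FS18}. Reaching the number $2^d$ by applying Helly's theorem at a vertex of a spanning tree is an idea of Shvartsman~\cite{Shv02}. Averaging over random partitions follows Lee and Naor~\cite{LN05}, our way of cutting a tree is that of~\cite{KPR93}, and random ultrametrics are from~\cite{Bar96,FRT04}. The new ingredients are the sweep (Lemma~\ref{lem:sweep}) and the confined slicing (Lemma~\ref{lem:slice}).

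\subsection{Definitions and notation}

Throughout, $X$ is a real Hilbert space, $B(a,r)$ is its closed ball with center $a$ and radius $r$, and $B=B(0,1)$. We fix an integer $m\ge1$. Let $\cK_m$ be the family of nonempty compact convex subsets of $X$ whose affine hull has dimension at most $m$, and let $D_\infty$ be the Hausdorff metric on it. We write
\[
h:=\min\{m+1,\ \dim X\}.
\]
The constants hidden in $O(\cdot)$ are absolute.

\begin{definition}[Locally selectable]
A map $F:M\to\cK_m$ is \emph{locally selectable} if it has a $1$-Lipschitz selection on every subset of $M$ with at most $2^h$ points.
\end{definition}

Since the sets $F(x)$ are convex, an average of selections is a selection. We use this repeatedly, along with two classical facts.

\begin{fact}[Helly's theorem]
If finitely many convex subsets of a $k$-dimensional affine space have empty intersection, then some $k+1$ or fewer of them have empty intersection.
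\end{fact}

\begin{fact}[Steiner point]\label{fact:steiner}
There is a map $\st:\cK_m\to X$ with $\st(K)\in K$ and
\[
\|\st(K)-\st(K')\|\le\sqrt{2m+2}\cdot D_\infty(K,K')\qquad\forall K,K'\in\cK_m.
\]
\end{fact}

The proof of Fact~\ref{fact:steiner} is recalled in Appendix~\ref{app:steiner}. A \emph{weighted tree} is a finite tree with nonnegative edge lengths. We identify it with its vertex set under the path distance, and we allow distinct vertices to be at distance zero. An \emph{ultrametric} is a metric $u$ with $u(x,z)\le\max\{u(x,y),u(y,z)\}$ for all $x,y,z$.

\section{Selections on small metric spaces}\label{sec:small}

Our first goal is a bound that depends on the number of points, but only through its logarithm.

\begin{proposition}\label{prop:small}
Let $(S,\rho)$ be a metric space with $n\ge2$ points, and let $F:S\to\cK_m$ be locally selectable. Then $F$ has a selection with Lipschitz constant
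\[
O\!\left(\frac{m^2\log n}{\log(m+2)}\right).
\]
\end{proposition}

\subsection{Sweeping a binary hierarchy}

A \emph{binary hierarchy} on $S$ is a rooted tree whose nodes are nonempty subsets of $S$. The root is $S$, the leaves are the singletons, and each internal node $v$ is the disjoint union of a left child $v^-$ and a right child $v^+$. Define $\sigma(v):=0$ for leaves, and
\begin{equation}\label{eq:sigma}
\sigma(v):=\diam_\rho(v)+2\sigma(v^-)+\sigma(v^+)
\end{equation}
for internal nodes.

\begin{lemma}[Sweep]\label{lem:sweep}
Let $(S,\rho)$ be a finite metric space with a binary hierarchy, and let $F:S\to\cK_m$ be locally selectable. Then $F$ has a selection $f$ such that $\|f(x)-f(y)\|\le2\sigma(v)$ for every node $v$ and all $x,y\in v$.
\end{lemma}

The idea is to set up one system of constraints for each point $z\in S$. Once $f(z)$ is fixed, the system for $z$ splits into independent parts, so Helly's theorem applies to it. Each system is a relaxation of the previous one, and the last one still implies the lemma.

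\begin{proof}
Number the points $1,\dots,n$ from left to right, so that every node is an interval of integers. For $1\le i<n$, let $v_i$ be the smallest node containing both $i$ and $i+1$. Thus $i=\max v_i^-$ and $i+1=\min v_i^+$. Put
\[
g_i:=\diam_\rho(v_i)+\sigma(v_i^-).
\]
Let $I(v):=\{i: i,i+1\in v\}$. By~\eqref{eq:sigma} and induction from the leaves,
\begin{equation}\label{eq:gaps}
\sum_{i\in I(v)}g_i=\sigma(v)\qquad\text{for every node }v.
\end{equation}
For $z\in S$, let $z[v]$ be the element of the interval $v$ that is closest to $z$ as an integer. Let $P_z$ be the convex set of all maps $f:S\to X$, not necessarily selections, such that every internal node $v$ satisfies
\begin{equation}\label{eq:system}
\big\|f(z[v^-])-f(z[v^+])\big\|\ \le\ \diam_\rho(v)+\sum_{\substack{i\in I(v^-)\cup I(v^+)\\ i<z}}g_i .
\end{equation}
Call a set $J\subseteq S$ \emph{$z$-feasible} if some $f\in P_z$ has $f(x)\in F(x)$ for all $x\in J$.

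\paragraph{The systems are nested.}
We claim that $P_z\subseteq P_{z+1}$ for $z<n$. Let $f\in P_z$. By~\eqref{eq:gaps}, constraint~\eqref{eq:system} for the node $v_z$ reads
\[
\|f(z)-f(z+1)\|\le\diam_\rho(v_z)+\sigma(v_z^-)=g_z .
\]
Now take any internal node $v$ and replace $z$ by $z+1$ in~\eqref{eq:system}. If $z\notin I(v^-)\cup I(v^+)$, neither side changes. Otherwise, one of the two arguments of $f$ moves from $z$ to $z+1$ and the other stays put. The left side then grows by at most $g_z$, and the right side grows by exactly $g_z$. Hence $f\in P_{z+1}$.

\paragraph{The last system suffices.}
Let $f\in P_n$. Constraint~\eqref{eq:system} now says that
\[
\|f(\max v^-)-f(\max v^+)\|\le\diam_\rho(v)+\sigma(v^-)+\sigma(v^+)=\sigma(v)-\sigma(v^-).
\]
Since $\max v=\max v^+$, induction from the leaves gives $\|f(x)-f(\max v)\|\le\sigma(v)$ for all $x\in v$. So it is enough to prove that $S$ is $n$-feasible.

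\paragraph{Small sets are $1$-feasible.}
The empty set is $1$-feasible because constant maps lie in $P_1$. Let $1\le|J|\le2^h$, and let $f$ be a $1$-Lipschitz selection on $J$. Extend it to $S$ by setting $f(x):=f(\min(w\cap J))$, where $w$ is the smallest node that contains $x$ and meets $J$. If a node $v$ meets $J$, then $f(v)=f(v\cap J)$. If it does not, then $f$ is constant on $v$. In both cases $\diam f(v)\le\diam_\rho(v)$, so $f\in P_1$.

\paragraph{Pruning at one point.}
Fix $z$, and let $W_1,\dots,W_q$ be the siblings of the nodes on the path from the leaf $\{z\}$ to the root. We call them the \emph{branches at $z$}. Together with $W_0:=\{z\}$ they partition $S$. Say that $J$ is \emph{thin at $z$} if $z\notin J$ or $J$ meets at most $h$ branches at $z$. We claim that every $z$-infeasible set $J$ has a $z$-infeasible subset that is thin at $z$.

We may assume $z\in J$. Each constraint~\eqref{eq:system} involves either two points of one branch, or $z$ and a point of one branch. For $i\ge1$, let $C_i$ be the set of values $f(z)$ over all maps $f:\{z\}\cup W_i\to X$ that satisfy the constraints involving $W_i$ and have $f(x)\in F(x)$ for $x\in J\cap W_i$. Let $C_0:=F(z)$. These sets are convex, and their intersection is empty because $J$ is $z$-infeasible.

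At most $h+1$ of them already have empty intersection. If $h=\dim X$, this is Helly's theorem in $X$. If $h=m+1$, apply Helly's theorem to the sets $C_i\cap C_0$, $i\ge1$, inside the affine hull of $C_0$, and add $C_0$ to the resulting subfamily. Now remove from $J$ every $W_i$ whose set $C_i$ was not chosen. What remains is $z$-infeasible and meets at most $h+1$ of $W_0,\dots,W_q$, so it is thin at $z$.

\paragraph{Pruning at all points.}
Suppose that $S$ is not $n$-feasible. Start with $J=S$ and prune at $z=n,n-1,\dots,1$ in turn. This is possible because a $z$-infeasible set is also $(z-1)$-infeasible. Thinness passes to subsets, so we end with a $1$-infeasible set $J$ that is thin at every point. In the binary tree formed by the paths from the root to the points of $J$, each leaf then has at most $h$ ancestors with two children. Therefore $|J|\le2^h$. But we showed that all such sets are $1$-feasible, a contradiction.
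\end{proof}

\subsection{Ultrametrics}

Lemma~\ref{lem:sweep} is useful when $\sigma(v)$ is not much larger than the diameter of $v$. This holds for an ultrametric whose scales are well separated and whose clusters have few children. Another application of Helly's theorem removes the condition on the number of children.

\begin{lemma}\label{lem:ultra}
Let $(S,\rho)$ be a finite metric space and let $F:S\to\cK_m$ be locally selectable. Let $u\ge\rho$ be an ultrametric on $S$ whose distinct nonzero values differ by factors of at least $A\ge4(m+2)$. Then $F$ has a selection $f$ with $\|f(x)-f(y)\|\le12(m+1)\,u(x,y)$ for all $x,y\in S$.
\end{lemma}

\begin{proof}
The closed balls of $u$, ordered by inclusion, form a rooted tree that we call the \emph{cluster tree}. Write $\delta_v$ for the $u$-diameter of a node $v$. Then $\delta_c\le\delta_v/A$ for every child $c$ of $v$, and $u(x,y)=\delta_v$ for the smallest node $v$ containing $x$ and $y$. Fix a linear order on $S$, let $x_v$ be the first point of $v$, and put $\Lambda:=4(m+1)$.

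By a \emph{subtree} we mean a set $\cT$ of nodes that contains the root and is closed under taking parents. A \emph{labeling} of $\cT$ is a choice of points $a_v\in F(x_v)$, $v\in\cT$, such that $\|a_v-a_c\|\le\Lambda\delta_v$ whenever $c\in\cT$ is a child of $v$. If the whole cluster tree has a labeling, then $f(x):=a_{\{x\}}$ is a selection. Summing along the paths from $\{x\}$ and $\{y\}$ to their lowest common ancestor gives
\[
\|f(x)-f(y)\|\le2\Lambda\,u(x,y)\,(1+A^{-1}+A^{-2}+\cdots)\le3\Lambda\,u(x,y),
\]
as required. So suppose, for a contradiction, that $\cT$ is an inclusion-minimal subtree with no labeling.

\paragraph{Few children.}
Suppose that some node $v$ has at least $m+2$ children in $\cT$. For each such child $c$, delete from $\cT$ the other children of $v$ and their descendants, and let $C_c\subseteq F(x_v)$ be the set of values $a_v$ over all labelings of the remaining subtree. The sets $C_c$ are convex, and any $m+1$ of them intersect by the minimality of $\cT$. By Helly's theorem they share a point. Labelings with this common value at $v$ can be combined into a labeling of $\cT$, which is impossible. So every node has at most $m+1$ children in $\cT$.

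Let $S':=\{x_v:v\in\cT\}$. Consider any node $w$, and a child $c$ of $w$ that contains a point $x_v$ with $v\in\cT$. Either $v\subseteq c$, and then $c\in\cT$; or $v\supseteq w$, and then $x_v=x_w$. Hence at most $m+2$ children of $w$ meet $S'$. In other words, every node of the cluster tree of $(S',u)$ has at most $m+2$ children.

\paragraph{Applying the sweep.}
We refine the cluster tree of $(S',u)$ to a binary hierarchy. If $w$ has children $c_1,\dots,c_r$, then for each $i<r$ we give the set $c_i\cup\dots\cup c_r$ the left child $c_i$ and the right child $c_{i+1}\cup\dots\cup c_r$. We claim that $\sigma(w)\le2(m+1)\delta_w$ for every node $w$ of this cluster tree. This is clear for leaves. For other nodes, \eqref{eq:sigma}, the inequality $\rho\le u$ and induction give
\[
\sigma(w)\le(r-1)\delta_w+2\sum_{i=1}^r\sigma(c_i)
\le(m+1)\delta_w+2(m+2)\cdot\frac{2(m+1)\delta_w}{A}\le2(m+1)\delta_w .
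\]
Lemma~\ref{lem:sweep} therefore yields a selection $f$ on $S'$ with $\|f(x)-f(y)\|\le\Lambda\,u(x,y)$. But then $a_v:=f(x_v)$ is a labeling of $\cT$, a contradiction.
\end{proof}

To pass to general metrics we use the embedding theorem of Fakcharoenphol, Rao and Talwar.

\begin{fact}[\cite{FRT04}]\label{fact:frt}
For every metric space $(S,\rho)$ with $n\ge2$ points there is a finitely supported random ultrametric $u$ on $S$ such that $u\ge\rho$ always, and $\E\,u(x,y)\le O(\log n)\cdot\rho(x,y)$ for all $x,y\in S$.
\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Take $u$ from Fact~\ref{fact:frt}. Rounding all nonzero distances up to a fixed discrete set of values preserves the ultrametric inequality. So, at the cost of a factor $2$, we may assume that these distances are powers of $2$. Let $s:=\lceil\log_2(4(m+2))\rceil$ and $A:=2^s\le8(m+2)$. Pick $\theta\in\{0,\dots,s-1\}$ uniformly at random, and round the nonzero distances up once more, to the set $\{2^\theta A^k:k\in\Z\}$. The resulting ultrametric $u'$ satisfies the hypothesis of Lemma~\ref{lem:ultra}, and
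\[
\E_\theta\,u'(x,y)=\frac{1+2+\dots+2^{s-1}}{s}\,u(x,y)\le\frac As\,u(x,y).
\]
Let $f$ be the average over $u'$ of the selections given by Lemma~\ref{lem:ultra}. Then $f$ is a selection, and its Lipschitz constant is at most $12(m+1)\cdot\frac As\cdot O(\log n)$.
\end{proof}

\section{Selections on trees}\label{sec:trees}

We now remove the dependence on the number of points when the metric comes from a tree. The information that we will have about small subsets takes the following form.

\begin{definition}[Chain]
A \emph{$\lambda$-chain of length $k$} on $(V,\rho)$ is a sequence of maps $G_0,\dots,G_k:V\to\cK_m$ such that
\[
G_{i+1}(x)\subseteq G_i(y)+\lambda\rho(x,y)B\qquad\forall x,y\in V,\quad 0\le i<k .
\]
Its \emph{dimension} is the largest dimension of a set $G_0(x)$.
\end{definition}

Taking $y=x$ shows that $G_0(x)\supseteq G_1(x)\supseteq\dots\supseteq G_k(x)$. Thus a chain attaches a nested sequence of bodies to each point, and the sequences at nearby points are interleaved.

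\begin{proposition}\label{prop:tree}
If $G_0,\dots,G_{3m+1}$ is a $1$-chain on a weighted tree, then $G_0$ has a selection with Lipschitz constant at most $2+1024\,m^{5/2}$.
\end{proposition}

The proof is by induction on the dimension of the chain. For the rest of the section we set
\[
R:=8m^{3/2},\qquad \lambda_j:=\Big(1+\frac1m\Big)^{(m-j)/2}\quad(0\le j\le m).
\]
Note that $\lambda_m=1$, and that $\lambda_j\le\sqrt e<2$ for all $j$.

\subsection{Lowering the dimension}

Suppose that one set of the chain contains a segment that is long compared to the diameter of the domain. We slice all the sets with the hyperplane bisecting this segment, and keep only the part near its midpoint. This confinement has two uses. It keeps the parameter $\lambda$ almost unchanged, and it tells us where \emph{every} selection of the new chain lies.

\begin{lemma}[Confined slicing]\label{lem:slice}
Let $1\le j\le m$ and $k=3j+1$. Let $G_0,\dots,G_k$ be a $\lambda_j$-chain of dimension at most $j$ on a set $U$ of diameter at most $\delta$, where $\delta>0$. Suppose that for some $x_0\in U$ the set $G_{k-2}(x_0)$ contains the two points $a\pm R\delta e$, where $\|e\|=1$. Then there is a $\lambda_{j-1}$-chain $G'_0,\dots,G'_{k-3}$ on $U$, of dimension at most $j-1$, with
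\[
G_0'(y)\subseteq G_0(y)\cap B(a,6m\delta)\qquad\forall y\in U.
\]
\end{lemma}

\begin{proof}
Translate so that $a=0$, and let $Q$ be the orthogonal projection onto $e^\perp$. For $0\le i\le k-3$, define
\[
G_i'(y):=G_i(y)\cap e^\perp\cap B\big(0,\,2(k-2-i)\delta\big).
\]
The stated inclusion holds because $2(k-2)\le6m$.

\paragraph{Nonempty, of lower dimension.}
For each $y\in U$, the chain property gives points $p^\pm(y)\in G_{k-3}(y)$ within distance $2\delta$ of $\pm R\delta e$. These satisfy
\begin{equation}\label{eq:poles}
\pm\ip{p^\pm(y)}{e}\ge(R-2)\delta\ge6m^{3/2}\delta,\qquad\|Qp^\pm(y)\|\le2\delta .
\end{equation}
The segment between them therefore crosses $e^\perp$ at a point of norm at most $2\delta$, and this point lies in every $G'_i(y)$. Moreover $G_0(y)$ is not contained in $e^\perp$, so $G_0(y)\cap e^\perp$ has dimension at most $j-1$.

\paragraph{The chain property.}
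Let $0\le i<k-3$, let $x,y\in U$, and let $b\in G'_{i+1}(x)$. Choose $b'\in G_i(y)$ with $\|b'-b\|\le\lambda_j\rho(x,y)$. By symmetry we may assume that $t:=-\ip{b'}{e}\ge0$. Write $p:=p^+(y)\in G_i(y)$, and move from $b'$ towards $p$ until we reach $e^\perp$:
\[
b'':=(1-\tau)b'+\tau p\in G_i(y)\cap e^\perp,\qquad
\tau:=\frac{t}{t+\ip pe}\le\frac{t}{6m^{3/2}\delta}.
\]
Since $b$ and $b''$ lie in $e^\perp$, we have $b''-b=(1-\tau)Q(b'-b)+\tau(Qp-b)$. By~\eqref{eq:poles},
\[
\|Qp-b\|\le2\delta+2(k-3)\delta\le6m\delta.
\]
Using Cauchy--Schwarz and the identity $\|Q(b'-b)\|^2+t^2=\|b'-b\|^2$, we obtain
\[
\|b''-b\|\le\|Q(b'-b)\|+\frac t{\sqrt m}\le\sqrt{1+\frac1m}\,\|b'-b\|\le\lambda_{j-1}\rho(x,y).
\]
In particular $\|b''\|\le\|b\|+2\delta\le2(k-2-i)\delta$. Hence $b''\in G_i'(y)$, as needed.
\end{proof}

\subsection{Patching the local selections}

The scale $\delta$ at which Lemma~\ref{lem:slice} applies varies from point to point, so we need partitions whose pieces have varying sizes. This is the only place where we use that the metric is a tree.

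\begin{lemma}\label{lem:partition}
Let $V$ be a subset of a weighted tree and let $r:V\to[0,\infty)$ be $1$-Lipschitz. There is a random partition $\cP$ of $V$ such that
\begin{itemize}
\item[(i)] every part $U$ satisfies $\diam U\le\min_{x\in U}r(x)$;
\item[(ii)] $\Pr[\cP\text{ separates }x\text{ and }y]\cdot\max\{r(x),r(y)\}\le8\rho(x,y)$ for all $x,y\in V$.
\end{itemize}
\end{lemma}

\begin{proof}
Root the tree at a vertex $o$, and let $\theta,\theta'$ be independent and uniform in $[0,1)$. For $\delta>0$, delete every edge whose two endpoints have different values of $\lfloor2\rho(o,\cdot)/\delta+\theta'\rfloor$, and call the remaining components \emph{$\delta$-pieces}. Each vertex is within distance $\delta/2$ of the top vertex of its piece, so $\delta$-pieces have diameter at most $\delta$. An edge of length $\ell$ is deleted with probability at most $2\ell/\delta$. Hence $x$ and $y$ lie in different $\delta$-pieces with probability at most $2\rho(x,y)/\delta$.

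Points with $r(x)=0$ form singleton parts. For every other point, let $\delta(x)$ be the largest number of the form $2^{i+\theta}$, $i\in\Z$, that is at most $r(x)$. Put $x$ and $y$ in the same part if $\delta(x)=\delta(y)$ and they lie in the same $\delta(x)$-piece. Then (i) holds.

For (ii), say $r(x)\ge r(y)$. We may assume $r(x)>8\rho(x,y)$, and then $r(y)>\frac78r(x)>0$. The probability that $\delta(x)\ne\delta(y)$ is at most
\[
\log_2\frac{r(x)}{r(y)}\le\frac{\rho(x,y)}{r(y)\ln2}\le\frac{2\rho(x,y)}{r(x)}.
\]
Since $\delta(x)>r(x)/2$, the probability that $x$ and $y$ lie in different $\delta(x)$-pieces is at most $4\rho(x,y)/r(x)$. Adding the two bounds gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Let $L_j:=2+128Rj$. We prove the following claim for $j=0,\dots,m$; the case $j=m$ is the proposition.
\begin{quote}
If $G_0,\dots,G_{3j+1}$ is a $\lambda_j$-chain of dimension at most $j$ on a subset $V$ of a weighted tree, then $G_0$ has an $L_j$-Lipschitz selection.
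\end{quote}
If $j=0$, then $G_1(x)=G_0(x)$ is a single point, and the chain property says that this point is a $\lambda_0$-Lipschitz function of $x$. Now let $j\ge1$ and $k:=3j+1$.

\paragraph{A scale and an anchor for each point.}
Define
\[
r(x):=\frac1{4R}\,\max_{y\in V}\Big(\diam G_{k-1}(y)-4\rho(x,y)\Big).
\]
This function is $1$-Lipschitz, and
\begin{equation}\label{eq:scale}
\diam G_{k-1}(x)\ \le\ 4R\,r(x)\ \le\ \diam G_{k-2}(x).
\end{equation}
For the first inequality take $y=x$. The second holds because $G_{k-1}(y)\subseteq G_{k-2}(x)+2\rho(x,y)B$ for every $y$.

For each $x$, pick any point $b(x)\in G_k(x)$. It is within distance $2\rho(x,y)$ of the set $G_{k-1}(y)$, which contains $b(y)$. So by~\eqref{eq:scale},
\begin{equation}\label{eq:anchor}
\|b(x)-b(y)\|\le2\rho(x,y)+4R\,r(y)\qquad\forall x,y\in V.
\end{equation}

\paragraph{Local selections.}
Let $U\subseteq V$ be nonempty with $\diam U\le\min_Ur$. We construct an $L_{j-1}$-Lipschitz selection $f_U$ of $G_0$ on $U$ such that
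\begin{equation}\label{eq:confined}
\|f_U(y)-b(y)\|\le6R\,r(y)\qquad\forall y\in U.
\end{equation}
Let $x_0$ minimize $r$ on $U$, and put $\delta:=r(x_0)$. If $\delta=0$, then $b$ is constant on $U$ by~\eqref{eq:anchor}, and we take $f_U:=b$.

Suppose $\delta>0$. The convex set $G_{k-2}(x_0)$ contains $b(x_0)$ and has diameter at least $4R\delta$, so it contains $b(x_0)+2R\delta e$ for some unit vector $e$. Apply Lemma~\ref{lem:slice} with $a:=b(x_0)+R\delta e$, and apply the induction hypothesis to the resulting chain, which has length $3(j-1)+1$. This gives an $L_{j-1}$-Lipschitz selection $f_U$ of $G_0$ with values in $B(a,6m\delta)$. By~\eqref{eq:anchor}, every $y\in U$ satisfies
\begin{align*}
\|f_U(y)-b(y)\|&\le\|f_U(y)-a\|+\|a-b(x_0)\|+\|b(x_0)-b(y)\|\\
&\le6m\delta+R\delta+(2\delta+4R\delta)\ \le\ 6R\delta .
\end{align*}
Since $\delta\le r(y)$, this proves~\eqref{eq:confined}.

\paragraph{Averaging.}
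Let $\cP$ be the random partition of Lemma~\ref{lem:partition}. Let $f_\cP$ agree with $f_U$ on each part $U$, and put $f:=\E f_\cP$. This is a finite average of selections of $G_0$, and hence a selection.

If $x$ and $y$ are in the same part, then $\|f_\cP(x)-f_\cP(y)\|\le L_{j-1}\rho(x,y)$. If they are not, then~\eqref{eq:anchor} and~\eqref{eq:confined} give
\[
\|f_\cP(x)-f_\cP(y)\|\le2\rho(x,y)+16R\max\{r(x),r(y)\}.
\]
The point is that this second bound does not involve $L_{j-1}$. Using $L_{j-1}\ge2$ and Lemma~\ref{lem:partition}(ii), we conclude that
\[
\|f(x)-f(y)\|\le L_{j-1}\rho(x,y)+16R\cdot8\rho(x,y)=L_j\,\rho(x,y).\qedhere
\]
\end{proof}

\section{Selections on all metric spaces}\label{sec:final}

We now combine the two propositions to prove our main result in its general form. Theorem~\ref{thm:intro} is the case $X=\R^d$ and $m=d$, where $h=d$.

\begin{theorem}[General form of Theorem~\ref{thm:intro}]\label{thm:main}
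Let $X$ be a real Hilbert space, $(M,\rho)$ a metric space, and $F:M\to\cK_m$. If $F$ has a $1$-Lipschitz selection on every subset of $M$ with at most $2^{\min\{m+1,\,\dim X\}}$ points, then $F$ has an $O(m^6)$-Lipschitz selection on $M$.
\end{theorem}

We need two lemmas of Fefferman and Shvartsman~\cite{FS18}. The first one builds a chain from selections on small subsets.

\begin{lemma}\label{lem:chain}
Let $M$ be finite, and suppose that $F:M\to\cK_m$ has a $1$-Lipschitz selection on every subset with at most $(m+2)^{k+1}$ points. Then there is a $1$-chain $G_0,\dots,G_k$ on $M$ with $G_0=F$.
\end{lemma}

\begin{proof}
For $x\in S\subseteq M$, let $\Gamma(x,S)$ be the set of values $f(x)$ over all $1$-Lipschitz selections $f$ on $S$. It is a compact convex subset of $F(x)$. Define
\[
G_i(x):=\bigcap\big\{\Gamma(x,S):\ x\in S\subseteq M,\ |S|\le(m+2)^i\big\}.
\]
Then $G_0=F$. For $i\le k$, any $m+1$ of the sets in this intersection share a point, because the union of the corresponding sets $S$ has a $1$-Lipschitz selection. By Helly's theorem, $G_i(x)$ is nonempty.

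Next let $a\in G_{i+1}(x)$ and $y\in M$. Take sets $S_0,\dots,S_m$ that contain $y$ and have at most $(m+2)^i$ points each. The set $\{x\}\cup S_0\cup\dots\cup S_m$ has at most $(m+2)^{i+1}$ points, so it has a $1$-Lipschitz selection $f$ with $f(x)=a$. The point $f(y)$ lies in each of the sets $\Gamma(y,S_l)\cap B(a,\rho(x,y))$. By Helly's theorem again, $G_i(y)$ meets $B(a,\rho(x,y))$.
\end{proof}

The second lemma reduces the problem to the Hausdorff metric, where the Steiner point solves it.

\begin{lemma}\label{lem:core}
Let $F:M\to\cK_m$. Suppose that for every weighted tree $T$ and every $1$-Lipschitz map $\pi:T\to M$, the map $F\circ\pi$ has an $L$-Lipschitz selection. Then $F$ has a selection with Lipschitz constant at most $\sqrt{2m+2}\cdot L$.
\end{lemma}

\begin{proof}
A \emph{tree over $x$} is a pair $(T,\pi)$ as above, together with a root that $\pi$ maps to $x$. Its \emph{value set} consists of the values at the root of all $L$-Lipschitz selections of $F\circ\pi$. This is a nonempty compact convex subset of $F(x)$. Let $C(x)$ be the intersection of the value sets of all trees over $x$. Finitely many trees over $x$ can be glued at their roots into a single one, whose value set lies in each of theirs. By compactness $C(x)$ is nonempty, so $C(x)\in\cK_m$.

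Let $a\in C(x)$ and $y\in M$. Given finitely many trees over $y$, glue them at their roots, and attach a new root over $x$ by an edge of length $\rho(x,y)$. The point $a$ belongs to the value set of this new tree. Hence the value sets of the given trees have a common point in $B(a,L\rho(x,y))$. By compactness, $C(y)$ meets this ball. Exchanging the roles of $x$ and $y$, we get
\[
D_\infty(C(x),C(y))\le L\rho(x,y).
\]
By Fact~\ref{fact:steiner}, the map $x\mapsto\st(C(x))$ is the required selection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The product $\prod_{x\in M}F(x)$ is compact, and each Lipschitz inequality is a closed condition on two of its coordinates. So we may assume that $M$ is finite.

By Proposition~\ref{prop:small}, there is $\Lambda=O(m^3)$ such that $F$ has a $\Lambda$-Lipschitz selection on every subset with at most $(m+2)^{3m+2}$ points. From now on use the metric $\Lambda\rho$, for which these selections are $1$-Lipschitz. Lemma~\ref{lem:chain} gives a $1$-chain $G_0,\dots,G_{3m+1}$ with $G_0=F$.

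If $\pi$ is a $1$-Lipschitz map from a weighted tree to $M$, then the maps $G_i\circ\pi$ form a $1$-chain on that tree. By Proposition~\ref{prop:tree}, $F\circ\pi$ has an $O(m^{5/2})$-Lipschitz selection. Lemma~\ref{lem:core} now gives a selection of $F$ that is $O(m^3)$-Lipschitz for $\Lambda\rho$, and hence $O(m^6)$-Lipschitz for $\rho$.
\end{proof}

\appendix

\section{Omitted proofs}\label{app}

\subsection{The Steiner Point in a Hilbert Space}\label{app:steiner}

\begin{proof}[Proof of Fact~\ref{fact:steiner}]
Let $Y\subseteq X$ be a finite-dimensional subspace containing $K$, and let $g$ be a standard Gaussian vector in $Y$. Write $h_K(y):=\max_{x\in K}\ip xy$ for $y\in Y$, and define
\[
\st(K):=\E\big[\nabla h_K(g)\big]=\E\big[h_K(g)\,g\big].
\]
The two expressions agree by Gaussian integration by parts. Almost surely $\nabla h_K(g)$ is the maximizer of $\ip{\cdot}{g}$ over $K$, so $\st(K)\in K$. This maximizer depends only on the projection of $g$ to the span of $K$, so the choice of $Y$ does not matter.

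Given $K,K'\in\cK_m$, take $Y$ of dimension at most $2m+2$ containing both. We have $|h_K(g)-h_{K'}(g)|\le D_\infty(K,K')\|g\|$. So for every unit vector $e\in Y$, Cauchy--Schwarz gives
\[
\ip{\st(K)-\st(K')}{e}\le D_\infty(K,K')\cdot\E\big[\|g\|\,|\ip ge|\big]\le\sqrt{2m+2}\cdot D_\infty(K,K').\qedhere
\]
\end{proof}

\subsection{A Polynomial Loss is Necessary}

Each coordinate is forced to zigzag at its own time scale. A small set of requests sees too few zigzags to make two coordinates move at once.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix an integer $q>2N$ with $(1-2N/q)^{-1}\le1+\eps$. Let $\eta_i:=q^{1-i}$ for $i=1,\dots,d$, and let $M:=\eta_d\Z\cap[0,1]$. For $t\in M$, let $F(t)$ consist of all $x\in[0,1]^d$ such that, for every $i$, we have $x_i=0$ if $t$ is an even multiple of $\eta_i$, and $x_i=\eta_i$ if $t$ is an odd multiple of $\eta_i$.

Each coordinate of a selection has total variation at least $1$ along $M$. Apply the triangle inequality to the vectors of absolute increments. It shows that the selection has length at least $\|(1,\dots,1)\|=\sqrt d$, so its Lipschitz constant is at least $\sqrt d$.

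Now let $S\subseteq M$ have at most $N$ points. Let $Z_i$ be the set of $t\in[0,1]$ within distance $\eta_i$ of $S$, and let $Z_{d+1}:=\varnothing$. We define continuous functions $f_i:[0,1]\to[0,\eta_i]$. On the grid $\eta_i\Z\cap[0,1]$, set $f_i:=\eta_i$ at the odd multiples of $\eta_i$ that belong to $S$, and $f_i:=0$ at all other points. On a grid interval whose two end values agree, keep $f_i$ constant.

Any other grid interval $I$ has an endpoint in $S$, so $I\subseteq Z_i$. Also, $I\setminus Z_{i+1}$ has measure at least $(1-2N/q)\eta_i$. Let $f_i$ move monotonically between its end values, at constant speed on $I\setminus Z_{i+1}$, and stand still on the rest of $I$. This speed is at most $1+\eps$.

The sets $Z_i\setminus Z_{i+1}$ are disjoint, so at most one coordinate moves at any time. Hence $(f_1,\dots,f_d)$ is $(1+\eps)$-Lipschitz, and by construction it is a selection on $S$.
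\end{proof}

\subsection{Interpolation by $C^{1,1}$ Functions}

We use the dimension-free form of Whitney's extension theorem.

\begin{fact}[\cite{Wel73,LeG09}]\label{fact:wells}
Let $E\subseteq\R^d$. Suppose that $\varphi:E\to\R$ and $g:E\to\R^d$ satisfy, for all $x,y\in E$,
\[
\|g(x)-g(y)\|\le L\|x-y\|,\qquad|\varphi(y)-\varphi(x)-\ip{g(x)}{y-x}|\le L\|x-y\|^2 .
\]
Then $\varphi$ extends to a function on $\R^d$ whose gradient is $O(L)$-Lipschitz.
\end{fact}

\begin{proof}[Proof of Corollary~\ref{cor:whitney}]
We may assume $|E|\ge2$. Let $M$ be the set of ordered pairs of distinct points of $E$. The distance between two different pairs is
\[
\rho\big((x,y),(x',y')\big):=\|y-x\|+\|x-x'\|+\|x'-y'\|,
\]
which defines a metric. Let
\[
F(x,y):=\big\{a\in B(0,D):\ip{a}{y-x}=\varphi(y)-\varphi(x)\big\},
\]
where $D$ is large.

Any $2^d$ pairs involve at most $2^{d+1}$ points, and on these $\varphi$ agrees with a function $\psi$ whose gradient is $1$-Lipschitz. By the mean value theorem, for each of these pairs $(x,y)$ there is a point $\xi$ on the segment $[x,y]$ with $\ip{\nabla\psi(\xi)}{y-x}=\varphi(y)-\varphi(x)$. The map $(x,y)\mapsto\nabla\psi(\xi)$ is $1$-Lipschitz for $\rho$. There are finitely many sets of pairs, so we can choose $D$ such that all these maps are selections of $F$.

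Theorem~\ref{thm:intro} now gives a $\gamma$-Lipschitz selection $f$ on $M$, with $\gamma=O(d^6)$. Put $g(x):=f(x,\hat x)$, where $\hat x$ is a point of $E\setminus\{x\}$ nearest to $x$. For $x\ne y$ we then have
\[
\|g(x)-g(y)\|\le3\gamma\|x-y\|\qquad\text{and}\qquad\|f(x,y)-g(x)\|\le2\gamma\|x-y\|.
\]
Since $\varphi(y)-\varphi(x)=\ip{f(x,y)}{y-x}$, the hypotheses of Fact~\ref{fact:wells} hold with $L=3\gamma$.
\end{proof}

\end{document}
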